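# Volumes of log canonical singularities over local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We shall estimate the volume of a tube around a log canonical singularity over a local field of characteristic $p>0$, in any dimension and without resolution of singularities. The volume grows more slowly than any exponential. It follows that the integrability exponent of an ideal is at least its log canonical threshold. We also obtain the optimal exponent in a uniform upper bound for the number of solutions of polynomial congruences modulo $t^n$.

## 1. Introduction

Let $k$ be a finite field of characteristic $p$, and put $F=k((t))$. The letter $k'$ denotes a finite extension of $k$, and $q$ its cardinality. The field $F'=k'((t))$ carries the $t$-adic order, the absolute value $q^{-\operatorname{ord}}$, and the Haar measure for which $k'[[t]]$ has volume $1$.

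Let $X\subset\mathbb A^m_F$ be a generically smooth affine variety of dimension $d\ge1$ with function field $K$, and let $\theta$ be a non-zero rational $d$-form on $X$. Let $\mathfrak b=\prod\mathfrak a_i^{c_i}$ be a formal product of non-zero ideals with real exponents. We fix generators of each $\mathfrak a_i$. The order of $\mathfrak a_i$ at a point or at a valuation is the least order of its generators, and we extend this linearly to $\mathfrak b$. Then
$$\mu=q^{-\operatorname{ord}\mathfrak b}\,|\theta|$$
is a measure on the set of smooth $F'$-points of $X$.

The *log discrepancy* of a prime divisor $E$ on a normal variety $Y$ birational over $X$ is
$$A(E)=1+\operatorname{ord}_E\theta+\operatorname{ord}_E\mathfrak b,$$
where $\theta$ is regarded as a rational section of $\omega_{Y/F}$. We call $(\theta,\mathfrak b)$ *log canonical* along a closed subset $Z\subset X$ if $A(E)\ge0$ whenever the center of $E$ meets $Z$. We call it *uniformly klt* at a point $x$ if for every non-zero $g\in\mathcal O(X)$ there is an $\epsilon>0$ such that $A(E)\ge\epsilon\operatorname{ord}_Eg$ whenever the center of $E$ contains $x$.

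A normal pair $(X,\Delta)$ with $K_X+\Delta$ $\mathbb R$-Cartier is locally of this form: we write $\operatorname{div}\theta+\Delta=-\sum c_i\operatorname{div}h_i$ and put $\mathfrak a_i=(h_i)$. A klt pair which has a log resolution is uniformly klt. So is a strongly $F$-regular pair, and in particular a smooth variety (cf. [HW]).

When a log resolution exists, the change of variables formula expresses the growth of $\mu$ in terms of log discrepancies. This is Igusa's method in characteristic $0$ ([I]; see [Y] for singular varieties). It shows that $|f|^{-s}$ is locally integrable on a smooth variety for $s<\operatorname{lct}(f)$.

In characteristic $p$ this method is not available in general. Glazer and Hendel [GH] proved that $|f|^{-s}$ is locally integrable for some $s>0$, and gave a lower bound in terms of the complexity of the equations. Zhu [Z] expressed the log canonical threshold by the dimensions of jet schemes. His formula controls the number of solutions modulo $t^n$ when $n$ is fixed and $q$ is large. It does not give the growth rate for a fixed $q$, because the constant supplied by Bézout's theorem is exponential in $n$.

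To state our result, we choose a non-zero $g\in\mathcal O(X)$ such that, on $\{g\ne0\}$, the variety $X$ is smooth, $\theta$ is regular and the $\mathfrak a_i$ are trivial. We fix finitely many equations for $Z$. Let $B_j(k')$ be the set of points of $X(F')\cap k'[[t]]^m$ at which these equations have order at least $j$.

**Theorem 1.** *Assume that $(\theta,\mathfrak b)$ is log canonical along $Z$. Then for every $\epsilon>0$ there exists a positive integer $j$ such that*
$$\mu\bigl(\{y\in B_j(k') : \operatorname{ord}g(y)=n\}\bigr)\le q^{\epsilon n}$$
*for all $n\ge j$ and all $k'$.*

In §3 we shall deduce that a uniformly klt singularity has finite volume, and that $|\mathfrak a|^{-s}$ is locally integrable on a smooth variety for $s<\operatorname{lct}(\mathfrak a)$. We shall also show that an ideal of $k[y_1,\dots,y_d]$ with log canonical threshold $c$ has at most $q^{(d-c+o(1))n}$ zeros modulo $t^n$, uniformly in $q$, and that the exponent $d-c$ cannot be lowered.

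## 2. Proof of Theorem 1

If the volume grows exponentially, then suitable points of the tubes converge to a real valuation with negative log discrepancy. This valuation need not be divisorial, and we shall use the Cartier operator to replace it by one which is.

Proper closed subvarieties have measure $0$ and will be neglected. If $z=(z_1,\dots,z_d)$ is a separating transcendence basis of $K/F$, then $z$ is étale on a dense open subset, and its fibers there have at most $[K:F(z)]$ points. Hence
$$\int_{z^{-1}(W)}|z^*\omega|\le[K:F(z)]\int_W|\omega|\tag{1}$$
for every rational $d$-form $\omega$ on $\mathbb A^d$ and every measurable set $W$.

**Lemma 2.** *(1) For a non-zero polynomial $P\in F[y_1,\dots,y_d]$, there exist $C,\delta>0$ such that the volume of $\{y\in k'[[t]]^d:\operatorname{ord}P(y)\ge l\}$ is at most $q^{C-\delta l}$ for all real $l$ and all $k'$.*

*(2) For $f\in K^\times$, there exists $M_f>0$ such that*
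$$\mu\bigl(\{y\in X(F')\cap k'[[t]]^m:\operatorname{ord}g(y)=n,\ |\operatorname{ord}f(y)|>M_fn\}\bigr)\le1$$
*for all $n\ge1$ and all $k'$.*

*Proof.* All constants below are independent of $n$ and $k'$. Since $q\ge2$, multiplicative constants can be absorbed in powers of $q$.

(1) We use induction on $d$, the case of constants being clear. We may assume that $P$ has degree $e>0$ in $y_d$, with leading coefficient $P_e$. The induction hypothesis applies to the set where $\operatorname{ord}P_e\ge l/2$. Off this set, we fix $y_1,\dots,y_{d-1}$. Then $\operatorname{ord}P\ge l$ implies $\operatorname{ord}(y_d-\beta)\ge l/2e$ for one of the $e$ roots $\beta$. Such $y_d$ form a set of volume at most $eq^{-l/2e}$.

(2) We can write $\theta=\sum b_I\,dy_I$ with $b_I\in\mathcal O(X)[1/g]$, where $y_I$ runs over the $d$-tuples of coordinates such that $dy_I\ne0$. Each $\mathfrak a_i$ contains a power of $g$. Hence $\mu\le q^{Cn}\sum|dy_I|$ on the set of integral points with $\operatorname{ord}g=n$.

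For each $I$ there is an equation $\sum_{i=0}^eP_i(y_I)f^i=0$ with polynomials $P_i$ such that $P_0P_e\ne0$. If $|\operatorname{ord}f(y)|>Mn$, then $\operatorname{ord}(P_0P_e)(y_I)\ge Mn-C'$. By the first assertion and the formula (1), the measure in question is at most $q^{(C''-\delta M)n}$. We take $M$ large. $\square$

From now on, a *valuation* means a real valuation which is trivial on $F$.

The space of absolute differentials $\Omega_K=\Omega_{K/\mathbb F_p}$ has dimension $d+1$. A tuple $z=(z_0,\dots,z_d)$ in $K^\times$ is a $p$-basis if and only if
$$\operatorname{dlog}z=\frac{dz_0}{z_0}\wedge\dots\wedge\frac{dz_d}{z_d}\ne0.$$
In this case every $f\in K$ is uniquely written as $\sum_{0\le\beta_i<p}f_\beta^pz^\beta$. The Cartier operator on $\Omega_K^{d+1}$ is given by $\mathcal C(f\operatorname{dlog}z)=f_0\operatorname{dlog}z$, and it does not depend on $z$.

For a non-zero $\Theta\in\Omega_K^{d+1}$, we put $\Phi_\Theta(f)=\mathcal C(f\Theta)/\Theta$. This map is additive, and $\Phi_\Theta(b^pf)=b\,\Phi_\Theta(f)$. For a valuation $w$ of $K$, we define
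$$a(w,\Theta)=\frac1{p-1}\sup_{\Phi_\Theta(f)\ne0}\bigl(w(f)-p\,w(\Phi_\Theta(f))\bigr)\in\mathbb R\cup\{\infty\}.$$
Since $\Phi_{b\Theta}(f)=\Phi_\Theta(bf)/b$, we have
$$a(w,b\Theta)=w(b)+a(w,\Theta).\tag{2}$$
This is a form of the log discrepancy studied by Canton [C]. The next lemma compares it with an expression modeled on Temkin's Kähler seminorm [T].

**Lemma 3.** *(1) We have $a(w,\Theta)=\sup_zw(\Theta/\operatorname{dlog}z)$, where $z$ runs over the $p$-bases of $K$.*

*(2) If $\Theta=\frac{dt}t\wedge\theta$, then $a(\operatorname{ord}_E,\Theta)\ge1+\operatorname{ord}_E\theta$ for every prime divisor $E$ over $X$.*

*Proof.* (1) Let $\kappa$ be the supremum. Taking $f=1$, we see that $a(w,\operatorname{dlog}z)\ge0$. Hence $a(w,\Theta)\ge\kappa$ by (2).

Assume that $\kappa<\infty$. Given $\eta>0$, we choose $z$ with $w(\Theta/\operatorname{dlog}z)\ge\kappa-\eta$, and put $D_i=z_i\,\partial/\partial z_i$. If $D_if\ne0$, then replacing $z_i$ by $f$ gives another $p$-basis and multiplies $\operatorname{dlog}z$ by $D_if/f$. Therefore $w(D_if)\ge w(f)-\eta$ for all $f$. Since
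$$f_0^p=\prod_{i=0}^d(1-D_i^{p-1})f,$$
we obtain $p\,w(f_0)\ge w(f)-(d+1)(p-1)\eta$. Thus $a(w,\operatorname{dlog}z)\le(d+1)\eta$, and $a(w,\Theta)\le\kappa+(d+1)\eta$.

(2) Let $Y$ be a regular affine neighborhood of the generic point of $E$, embedded in an affine space over $F$. Its conormal sequence of absolute differentials is an exact sequence of locally free sheaves. Taking determinants, we see that $\theta\mapsto\frac{dt}t\wedge\theta$ identifies $\omega_{Y/F}$ with $\Omega^{d+1}_{Y/\mathbb F_p}$.

At the generic point of $E$, the latter sheaf is generated by $dz_0\wedge\dots\wedge dz_d$, where $z_0$ is a uniformizer and $z_1,\dots,z_d$ are units lifting a $p$-basis of the residue field. Hence $\operatorname{ord}_E(\Theta/\operatorname{dlog}z)=1+\operatorname{ord}_E\theta$, and the first assertion applies. $\square$

We give the set of valuations of a field the topology generated by the sets $\{w:w(f)\in J\}$ and $\{w:w(f)=0\}$, where $f\ne0$ and $J$ is an open interval. In particular, the condition $w(f)\ge0$ is open.

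Let $x_1,\dots,x_d$ be a separating transcendence basis of $K/F$, and put $L=F(x_1,\dots,x_d)$. For a non-trivial valuation $w$ of $K$ with restriction $u$ to $L$, let $T_w:\widehat K_w\to\widehat L_u$ be the trace map of the completions. We put
$$\operatorname{diff}(w)=\inf_{T_w(f)\ne0}\bigl(u(T_w(f))-w(f)\bigr).$$
This is a non-negative real number. Part (1) of the following lemma is a ramification formula (cf. [T]).

**Lemma 4.** *(1) For a non-zero $\Theta\in\Omega_L^{d+1}$, we have $a(w,\Theta)=a(u,\Theta)+\operatorname{diff}(w)$.*

*(2) Let $\mathcal U$ be a neighborhood of $w$, and let $\eta>0$. Then every valuation $u'$ of $L$ sufficiently close to $u$ has an extension $w'\in\mathcal U$ with $\operatorname{diff}(w')<\operatorname{diff}(w)+\eta$.*

*Proof.* (1) The tuple $(t,x_1,\dots,x_d)$ is a $p$-basis of both fields. So the operator $\Phi=\Phi_\Theta$ of $K$ restricts to that of $L$, and $a(w,\Theta)\ge a(u,\Theta)$. We may therefore assume that $a(u,\Theta)<\infty$. Then $\Phi$ extends continuously to $\widehat L_u$.

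If $\{e_i\}$ is a basis of $K/L$, then so is $\{e_i^p\}$ by separability, and
$$\Phi\Bigl(\sum l_ie_i^p\Bigr)=\sum\Phi(l_i)e_i.$$
This formula extends $\Phi$ continuously to $K\otimes_L\widehat L_u$, which is the product of the completions of $K$ over $u$. The extension acts on each factor separately, because an idempotent is its own $p$-th power. It commutes with the trace, because $\operatorname{Tr}(e_i^p)=\operatorname{Tr}(e_i)^p$. Thus $\Phi$ is continuous on $\widehat K_w$, so that $a(w,\Theta)<\infty$, and $T_w\Phi=\Phi T_w$.

Now we write $p\,u(T_w\Phi f)-w(f)$ in two ways:
$$p\bigl(u(T_w\Phi f)-w(\Phi f)\bigr)+\bigl(p\,w(\Phi f)-w(f)\bigr)
=\bigl(p\,u(\Phi T_wf)-u(T_wf)\bigr)+\bigl(u(T_wf)-w(f)\bigr).$$
On the left, multiplying $f$ by a $p$-th power makes $\Phi f$ an arbitrary non-zero element and does not change the second term. On the right, multiplying $f$ by an element of $\widehat L_u$ makes $T_wf$ an arbitrary non-zero element and does not change the second term. So on each side the infimum over $f$ is the sum of the two infima. Therefore
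$$p\operatorname{diff}(w)-(p-1)a(w,\Theta)=-(p-1)a(u,\Theta)+\operatorname{diff}(w).$$

(2) We choose $b_1\in\widehat K_w$ with $T_w(b_1)=1$ and $-w(b_1)<\operatorname{diff}(w)+\eta$. We approximate $(b_1,0,\dots,0)\in K\otimes_L\widehat L_u$ by an element of $K$, and divide that element by its trace. We obtain $b\in K$ such that $\operatorname{Tr}_{K/L}(b)=1$, $w(b)=w(b_1)$, and $b$ has positive value at every extension of $u$ other than $w$.

Suppose that the assertion fails for a net of non-trivial valuations $u_\lambda$ converging to $u$. The local traces of $b$ add up to $1$. Hence $u_\lambda$ has an extension $w_\lambda$ with $u_\lambda(T_{w_\lambda}b)\le0$, and then
$$0\le\operatorname{diff}(w_\lambda)\le-w_\lambda(b).\tag{3}$$

Let $f\in K^\times$, and let $\sum\gamma_if^i=0$ be its minimal equation over $L$. Two non-zero terms have the same value, so
$$w_\lambda(f)=\frac{u_\lambda(\gamma_i/\gamma_l)}{l-i}$$
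for some $i<l$. After passing to an ultranet, the pair $(i,l)$ is eventually constant for each $f$. It follows that $w_\lambda(f)$ converges, and that it is eventually $0$ if its limit is $0$. Thus $w_\lambda$ converges in our topology to an extension of $u$.

By (3), this extension has non-positive value at $b$, so it is $w$. Hence eventually $w_\lambda\in\mathcal U$ and, by (3) again, $\operatorname{diff}(w_\lambda)<\operatorname{diff}(w)+\eta$. This is a contradiction. $\square$

Next we move a valuation of $L$ in the direction of one variable. The truncation used below goes back to MacLane [M]; we recall its construction by a minimal pair (cf. [APZ]). What we need is that it does not increase the log discrepancy.

**Lemma 5.** *Let $L_0=F(x_1,\dots,x_{d-1})$, $x=x_d$, and*
$$\Theta=\frac{dt}t\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_{d-1}}{x_{d-1}}\wedge dx.$$
*Every neighborhood of a valuation $u$ of $L=L_0(x)$ contains a valuation $u'$ with the following properties:*

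*(a) $u'=u$ on $L_0$;*

*(b) there is a non-constant $Q\in L_0[x]$ such that $u'(\sum\gamma_iQ^i)=\min u'(\gamma_iQ^i)$ for all $\gamma_i\in L_0$;*

*(c) $a(u',\Theta)\le a(u,\Theta)$.*

*Proof.* We may assume that the neighborhood is defined by finitely many rational functions. Let $f\in L_0[x]$ be the product of $x$ and all their numerators and denominators.

We extend $u$ to $\overline{L_0}(x)$, and let $\rho_0$ be the maximum of $u(x-\beta)$ over the roots $\beta$ of $f$. Among the $b\in\overline{L_0}$ with $u(x-b)\ge\rho_0$, we choose one of least degree over $L_0$. Let $Q$ be its minimal polynomial. We replace $b$ by a root of $Q$ for which $\rho=u(x-b)$ is maximal. Let $u'$ be the Gauss valuation
$$u'\Bigl(\sum\gamma_i(x-b)^i\Bigr)=\min\bigl(u(\gamma_i)+i\rho\bigr).$$
We have $u'\le u$ on polynomials, and $u'(x-\beta)=u(x-\beta)$ whenever $u(x-\beta)\le\rho$. Hence $u'=u$ on $Q$ and on all factors of $f$. So $u'$ lies in the given neighborhood, and (a) is clear.

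Let $h\in L_0[x]$ be non-zero with $\deg h<\deg Q$. By the choice of $b$, every root $\beta$ of $h$ satisfies $u(x-\beta)<\rho$. Thus $u'(h)=u(h)$. Moreover, the initial form of $h$ for $u'$ has degree $0$ in the initial form of $x-b$, whereas that of $Q$ has positive degree. So there is no cancellation in a $Q$-adic expansion:
$$u'\Bigl(\sum h_iQ^i\Bigr)=\min u(h_iQ^i)\qquad(\deg h_i<\deg Q).\tag{4}$$
This gives (b).

For (c), we may assume that $\alpha=a(u,\Theta)$ is finite. Every element of $L$ is a polynomial divided by a $p$-th power, so it is enough to test $\Phi=\Phi_\Theta$ on a polynomial $P$. We write $P=\sum P_iQ^{pi}$ with $\deg P_i<p\deg Q$. Then
$$\Phi(P)=\sum\Phi(P_i)Q^i.$$
For $\gamma\in L_0$, the element $\Phi(\gamma x^l)$ lies in $L_0\,x^{(l+1)/p-1}$ if $p\mid l+1$, and is $0$ otherwise. Hence $\Phi(P_i)$ is a polynomial of degree less than $\deg Q$. By (4),
$$\begin{aligned}
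p\,u'(\Phi(P))&=\min\bigl(p\,u(\Phi(P_i))+pi\,u(Q)\bigr)\\
&\ge\min\bigl(u(P_i)+pi\,u(Q)\bigr)-(p-1)\alpha\\
&\ge\min\bigl(u'(P_i)+pi\,u(Q)\bigr)-(p-1)\alpha=u'(P)-(p-1)\alpha.
\end{aligned}$$
This proves (c). $\square$

**Lemma 6.** *Let $w$ be a non-trivial valuation of $K$ which has a center on $X$, and assume that $a(w,\Theta)<\alpha$ for a real number $\alpha$. Then every neighborhood $\mathcal U$ of $w$ contains a valuation $w'=\lambda\operatorname{ord}_E$, $\lambda>0$, which has the same center on $X$ and satisfies $a(w',\Theta)<\alpha$.*

*Proof.* We say that a valuation is *monomial* in $x_1,\dots,x_s\in K^\times$ if the value of every polynomial in the $x_i$ over $F$ is the least value of its terms. We shall prove the following assertion by descending induction on $s\le d$.

$(*_s)$ *Let $w$ be non-trivial and monomial in $x_1,\dots,x_s$, with $a(w,\Theta)<\alpha$. Then every open neighborhood $\mathcal U$ of $w$ contains a valuation $w'=\lambda\operatorname{ord}_E$ which is monomial in $x_1,\dots,x_s$ and satisfies $a(w',\Theta)<\alpha$.*

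We may assume that all members of $\mathcal U$ are non-trivial. We first reduce to the case in which the $x_i$ are part of a separating transcendence basis. Let $\xi_1,\dots,\xi_d$ be such a basis, put $x_i=0$ for $i>s$, and set $x_i'=x_i+b^p\xi_i$ with $b\in K^\times$. The form $dx'_1\wedge\dots\wedge dx'_d\in\Omega^d_{K/F}$ is a polynomial in $b^p$ with non-zero leading coefficient. Since $w$ is non-trivial, we can choose $b$ so that this form is non-zero and $w(x_i'/x_i-1)>0$ for $i\le s$.

We shrink $\mathcal U$ so that these inequalities hold on it. A member of $\mathcal U$ is then monomial in $x_1,\dots,x_s$ if and only if it is monomial in $x_1',\dots,x_s'$. So we replace the $x_i$ by the $x_i'$, and put $L=F(x_1,\dots,x_d)$ and $u=w|_L$.

If $\Theta=h\Theta_L$ with $\Theta_L\in\Omega_L^{d+1}$, then (2) and Lemma 4 (1) give
$$a(w',\Theta)=w'(h)+a(w'|_L,\Theta_L)+\operatorname{diff}(w').$$
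By Lemma 4 (2), every $u'$ which is sufficiently close to $u$ and satisfies $a(u',\Theta_L)\le a(u,\Theta_L)$ therefore extends to a valuation $w'\in\mathcal U$ with $a(w',\Theta)<\alpha$. We apply this in two cases.

*Case 1.* Assume that $s=d$. We take $\Theta_L=\operatorname{dlog}(t,x_1,\dots,x_d)$. Its Cartier operator sends $Fx^\beta$ into $Fx^{\beta/p}$ if $\beta\in p\mathbb Z^d$, and to $0$ otherwise. It also fixes $1$. Hence $a(u',\Theta_L)=0$ for every monomial valuation $u'$.

Let $V$ be the smallest linear subspace of $\mathbb R^d$ defined over $\mathbb Q$ which contains $(u(x_1),\dots,u(x_d))$. We approximate this vector by rational points of $V$. All integral linear relations among the weights are preserved, so the corresponding monomial valuations $u'$ converge to $u$ in our topology. An extension of such a $u'$ to $K$ is discrete, and its residue field has transcendence degree $d-1$ over $F$. It is therefore a positive multiple of some $\operatorname{ord}_E$.

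*Case 2.* Assume that $s<d$. We take $\Theta_L$, $u'$ and $Q$ from Lemma 5. The resulting $w'\in\mathcal U$ is monomial in $x_1,\dots,x_s,Q$, and we apply $(*_{s+1})$ to it.

This proves $(*_s)$ for all $s$. Finally, let $\mathfrak p\subset\mathcal O(X)$ be the center of $w$, and let $x_1,\dots,x_s\in\mathcal O(X)$ lift a transcendence basis of $\mathcal O(X)/\mathfrak p$. Then $w$ is monomial in the $x_i$, with $w(x_i)=0$. We shrink $\mathcal U$ so that its members are non-negative on the coordinates of $X$, positive on generators of $\mathfrak p$, and zero on the $x_i$. The center $\mathfrak p'$ of the valuation given by $(*_s)$ contains $\mathfrak p$, and the $x_i$ remain algebraically independent modulo $\mathfrak p'$. Hence $\mathfrak p'=\mathfrak p$. $\square$

*Proof of Theorem 1.* Suppose that the assertion fails for some $\epsilon>0$. Then for every $j$ there exist $n\ge j$ and $k'$ such that the set
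$$S_j=\{y\in B_j(k'):\operatorname{ord}g(y)=n\}$$
has measure greater than $q^{\epsilon n}$. For $z\in(K^\times)^d$, we write
$$\omega_z=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}\in\Omega^d_{K/F}.$$

Let $\Sigma$ be a finite subset of $K^\times$. We claim that for all large $j$ there is a point $y\in S_j$, outside any prescribed proper closed subvariety, such that
$$|\operatorname{ord}f(y)|\le M_fn\qquad(f\in\Sigma),\tag{5}$$
$$\operatorname{ord}(\theta/\omega_z)(y)+\operatorname{ord}\mathfrak b(y)<-\epsilon n/2\qquad(z\in\Sigma^d,\ \omega_z\ne0).\tag{6}$$
By Lemma 2, the subset where (5) fails has measure at most $\#\Sigma$. On the subset where (5) holds and (6) fails for a given $z$, we have $\mu\le q^{\epsilon n/2}|\omega_z|$. A subset of $(F'^\times)^d$ on which the orders of all coordinates are fixed has volume less than $1$ for the invariant form. So by (1), the second subset has measure at most
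$$[K:F(z)]\,(2Mn+1)^d\,q^{\epsilon n/2},\qquad M=\max_{f\in\Sigma}M_f.$$
For large $n$, the sum of these finitely many bounds is less than $q^{\epsilon n}$, whatever $q\ge2$ is. The claim follows.

We choose such a point $y$ for each $\Sigma$ and each sufficiently large $j$. On the set of these pairs $(\Sigma,j)$, we take an ultrafilter along which $j\to\infty$ and $\Sigma$ exhausts $K^\times$. By (5), the limit
$$w(f)=\lim\frac{\operatorname{ord}f(y)}n$$
is a real number for every $f\in K^\times$. It defines a valuation which is trivial on $F$, is non-negative on $\mathcal O(X)$, and satisfies $w(g)=1$.

The center $\mathfrak p$ of $w$ meets $Z$. Otherwise $1=f+f'$ with $f\in\mathfrak p$ and $f'$ in the ideal generated by the equations of $Z$. Then $\operatorname{ord}f'(y)>0$ for large $j$, so $\operatorname{ord}f(y)=0$ and $w(f)=0$, which is absurd.

By (6), we have
$$w(\theta/\omega_z)\le-w(\mathfrak b)-\epsilon/2\qquad\text{whenever }\omega_z\ne0.\tag{7}$$

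We now pass from relative to absolute differentials. Put $\Theta=\frac{dt}t\wedge\theta$. Let $z=(z_0,\dots,z_d)$ be a $p$-basis of $K$, and write $\operatorname{dlog}z=h\Theta$. Evaluation at $y$ followed by $t\,d/dt$ is a derivation $D_y:\mathcal O_{X,y}\to F'$. It satisfies $D_y(t)=t$ and $D_y(z_i)/z_i(y)\in k'[[t]]$. We contract the equality $\operatorname{dlog}z=h\Theta$ with $D_y$ and project to the fiber of $\Omega^d_{X/F}$ at $y$. We obtain
$$h(y)\,\theta(y)=\sum_{i=0}^d(-1)^i\,\frac{D_y(z_i)}{z_i(y)}\,\omega_{z^{(i)}}(y),$$
where $z^{(i)}$ is $z$ with $z_i$ omitted. Hence $w(h)\ge\min_iw(\omega_{z^{(i)}}/\theta)$. By (7) and Lemma 3 (1),
$$a(w,\Theta)+w(\mathfrak b)\le-\epsilon/2.$$

The function $w'\mapsto w'(\mathfrak b)$ is continuous. So Lemma 6 gives a valuation $w'=\lambda\operatorname{ord}_E$ with center $\mathfrak p$ such that $a(w',\Theta)+w'(\mathfrak b)<0$. Then $A(E)<0$ by Lemma 3 (2). This contradicts the log canonicity along $Z$. $\square$

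**Remark 7.** (1) The bound $q^{\epsilon n}$ cannot be replaced by a constant. For $X=Z=\mathbb A^d$, $g=y_1\cdots y_d$ and $\theta=g^{-1}dy_1\wedge\dots\wedge dy_d$, the volume grows like $n^{d-1}$.

(2) Our argument determines only exponential rates of growth. It does not prove the rationality of Igusa's zeta function. Nor does it show that a klt pair without a known log resolution is uniformly klt, and this is the reason for the hypothesis in Corollary 9. No such hypothesis is needed in Theorem 1 or in Corollaries 10 and 11.

**Example 8.** The log discrepancies in Theorem 1 are taken over $F$, and this gives more than a statement over $\overline F$. Let $X=\mathbb A^2$, $\theta=dy_1\wedge dy_2$, $g=y_1^p+ty_2^p$ and $\mathfrak b=(g)^{-2/p}$. The blow-up of the origin is a log resolution over $F$. The exceptional curve has log discrepancy $0$, and the strict transform of $\{g=0\}$ has log discrepancy $1-2/p$. So $(\theta,\mathfrak b)$ is log canonical. Over $\overline F$, however, $g$ is the $p$-th power of a linear form, and the corresponding line has log discrepancy $-1$.

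## 3. Integrability and congruences

**Corollary 9.** *If $(\theta,\mathfrak b)$ is uniformly klt at $x\in X(F)$, then some neighborhood of $x$ in $X(F)$ has finite measure.*

*Proof.* We may assume that $x$ is the origin, and we take $Z=\{x\}$. We choose $\epsilon>0$ such that $(\theta,\mathfrak b\cdot(g)^{-2\epsilon})$ is log canonical at $x$. Theorem 1 for this pair gives
$$\mu(\{y\in B_j(k):\operatorname{ord}g(y)=n\})\le q^{-\epsilon n}\qquad(n\ge j).$$
The part of $B_j(k)$ where $\operatorname{ord}g<j$ is a compact subset of $\{g\ne0\}$, so it has finite measure. $\square$

Now let $X$ be smooth, let $x\in X(F)$, and let $\theta$ be a generator of $\omega_X$ at $x$. We write $A_X(E)=1+\operatorname{ord}_E\theta$. For a non-zero ideal $\mathfrak a$ vanishing at $x$, the *log canonical threshold* $\operatorname{lct}_x(X,\mathfrak a)$ is the infimum of $A_X(E)/\operatorname{ord}_E\mathfrak a$ over the divisors whose centers contain $x$.

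For any finite extension $F_1$ of $F$, the *integrability exponent* $\sigma_x(\mathfrak a,F_1)$ is the supremum of the $s$ such that $|\mathfrak a|^{-s}|\theta|$ is integrable near $x$ in $X(F_1)$. Here $|\mathfrak a|$ is the maximum of the absolute values of the generators.

**Corollary 10.** *We have*
$$\sigma_x(\mathfrak a,F)\ge\operatorname{lct}_x(X,\mathfrak a),\qquad
\inf_{F_1}\sigma_x(\mathfrak a,F_1)=\operatorname{lct}_x(X_{\overline F},\mathfrak a).$$

*Proof.* Let $c=\operatorname{lct}_x(X,\mathfrak a)$ and $0<s<c$. Then
$$A_X(E)-s\operatorname{ord}_E\mathfrak a\ge(1-s/c)A_X(E).$$
Since $X$ is uniformly klt at $x$, so is $(\theta,\mathfrak a^{-s})$. The inequality follows from Corollary 9.

We next check that the threshold does not increase on passing to $\overline F$. Let $E$ be a prime divisor on a regular model $Y$. Then $Y_{\overline F}$ is a reduced local complete intersection, and the canonical divisor of its normalization is the pull-back of $K_Y$ minus the conductor. So a divisor $\overline E$ over $E$ with ramification index $e$ satisfies
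$$A_{X_{\overline F}}(\overline E)\le1+e(A_X(E)-1)\le eA_X(E),\qquad
\operatorname{ord}_{\overline E}\mathfrak a=e\operatorname{ord}_E\mathfrak a.\tag{8}$$
If the center of $E$ contains the rational point $x$, then so does the center of $\overline E$. Applying this and the first inequality over $F_1$, we get $\sigma_x(\mathfrak a,F_1)\ge\operatorname{lct}_x(X_{\overline F},\mathfrak a)$.

Conversely, let $s>\operatorname{lct}_x(X_{\overline F},\mathfrak a)$. There is a prime divisor $E$ on a normal variety $Y$, proper and birational over $X_{\overline F}$, whose center contains $x$ and which satisfies
$$\nu=A_{X_{\overline F}}(E)-s\operatorname{ord}_E\mathfrak a<0.$$
Let $E^0\subset E$ be a dense open subset along which $Y$ and $E$ are smooth, and along which $\theta$ and $\mathfrak a$ vanish only on $E$, with constant order and with $\mathfrak a\mathcal O_Y$ invertible. We take a morphism from a smooth connected curve to $E$ whose image meets both $E^0$ and the fiber over $x$.

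We choose $F_1$ over which all these objects are defined, including a point of the curve over $x$. By the implicit function theorem on the curve, $E^0(F_1)$ contains points whose images are arbitrarily close to $x$. Near such a point, the density of $|\mathfrak a|^{-s}|\theta|$ is comparable to $|z|^{\nu-1}$, where $z$ is a local equation of $E$. It is not integrable, so $\sigma_x(\mathfrak a,F_1)\le s$. $\square$

**Corollary 11.** *Let $\mathfrak a\subset k[y_1,\dots,y_d]$ be a non-zero proper ideal, and let $c$ be its log canonical threshold on $\mathbb A^d_{\overline k}$. Let $N_n(k')$ be the number of common zeros of $\mathfrak a$ in $(k'[t]/(t^n))^d$. For every $\epsilon>0$ there exists $n_0$ such that*
$$N_n(k')\le q^{(d-c+\epsilon)n}$$
*for all $n\ge n_0$ and all $k'$. On the other hand, there exists $k'$ such that $N_n(k')>q^{(d-c-\epsilon)n}$ for infinitely many $n$.*

*Proof.* By [Z], over a perfect field the log canonical threshold of $\mathfrak a$ equals
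$$d-\sup_{n\ge1}\frac{\dim J_{n-1}}n,$$
where $J_{n-1}$ is the scheme of $(n-1)$-jets of the zero scheme of $\mathfrak a$. So the threshold over $\overline F$ is also $c$. By (8), the pair $(dy_1\wedge\dots\wedge dy_d,\mathfrak a^{-c})$ is log canonical along $Z=X=\mathbb A^d_F$.

Let $g$ be one of the non-zero generators of $\mathfrak a$. We take $C$ and $\delta$ from Lemma 2 (1) for $P=g$, and an integer $M\ge1$ with $\delta M\ge c+1$. The number $q^{-dn}N_n(k')$ is the volume of $\{y\in k'[[t]]^d:\operatorname{ord}\mathfrak a(y)\ge n\}$. On this set we have $\operatorname{ord}g\ge n$, and the Haar measure is at most $q^{-cn}\mu$.

We apply Theorem 1 with $\epsilon/2M$ to the parts where $\operatorname{ord}g=n,\dots,Mn$, and Lemma 2 (1) to the rest. For large $n$, we obtain
$$q^{-dn}N_n(k')\le Mn\,q^{(-c+\epsilon/2)n}+q^{C-(c+1)n}\le q^{(-c+\epsilon)n},$$
uniformly in $k'$.

For the last assertion, let $c<s<c+\epsilon$. We take a divisor $E$ over $\mathbb A^d_{\overline k}$ whose log discrepancy is less than $s\operatorname{ord}_E\mathfrak a$. We choose $k'$ such that $E$ is defined over $k'$ and the open set $E^0$ in the proof of Corollary 10 has a $k'$-point. Then $|\mathfrak a|^{-s}$ is not integrable on $k'[[t]]^d$, so the series $\sum_nq^{(s-d)n}N_n(k')$ diverges. This would be impossible if $N_n(k')\le q^{(d-c-\epsilon)n}$ held for all large $n$. $\square$
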